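\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}_\infty}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title[Subspaces of spaces with the scalar-plus-compact property]
{On subspaces of Banach spaces with the scalar-plus-compact property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which separable Banach spaces embed into an $\LL$-space on which every operator is a multiple of the identity plus a compact operator. A separable space $X$ admits such an embedding if and only if either $X^*$ is separable and $X$ does not contain $c_0$, or every operator from $C([0,1])$ into $X$ is compact. The superspace can always be taken separable. This settles a problem of Argyros and Haydon. In particular, every separable reflexive space embeds into an isomorphic predual of $\ell_1$ with the scalar-plus-compact property, which was previously known for spaces of Szlenk index $\omega$.
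\end{abstract}

\maketitle

\section{Introduction}

A Banach space has the \emph{scalar-plus-compact property} if every operator on it is a compact perturbation of a multiple of the identity. Lindenstrauss asked for an infinite dimensional example, and Argyros and Haydon \cite{AH} found one among the $\LL$-spaces. Spaces with this property are indecomposable. The problem of describing the subspaces of indecomposable spaces therefore has a more demanding companion:

\begin{question}\label{question}
Which separable Banach spaces embed into an $\LL$-space with the scalar-plus-compact property?
\end{question}

Argyros and Haydon asked whether it is enough not to contain $c_0$ (the second part of Problem 9.6 in the arXiv version of \cite{AH}). They also announced an example containing $\ell_1$, obtained with Raikoftsalis. The best general result known to us is due to Argyros, Freeman, Haydon, Odell, Raikoftsalis, Schlumprecht and Zisimopoulou \cite{seven}. It gives the embedding for separable reflexive spaces of Szlenk index $\omega$, and so for separable uniformly convex spaces. Later developments of these methods are described in the introduction of \cite{LS}.

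More has been proved when the superspace is only required to be indecomposable. Argyros and Raikoftsalis \cite{AR} treated all separable reflexive spaces. Koszmider and Silber \cite{KS} treated all spaces of density at most the continuum without an $\ell_\infty$ quotient. Their superspaces are of the form $C(K)$, so they contain $c_0$ and fail the scalar-plus-compact property.

We answer Question \ref{question} completely.

\begin{theorem}\label{main}
For a separable Banach space $X$ the following are equivalent:
\begin{enumerate}
\item $X$ embeds into an $\LL$-space with the scalar-plus-compact property.
\item $X$ embeds into a separable $\LL$-space $Y$ with the scalar-plus-compact property.
\item At least one of the following holds:
\begin{enumerate}[(a)]
\item $X^*$ is separable and $X$ does not contain $c_0$;
\item every operator from $C([0,1])$ into $X$ is compact.
\end{enumerate}
\end{enumerate}
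In case (a) the space $Y$ can be chosen with $Y^*$ isomorphic to $\ell_1$.
\end{theorem}

\begin{proof}
Clearly (2) implies (1), and (1) implies (3) by Proposition \ref{obstructions}.

Assume (3). In case (a) let $Z\supseteq X$ be given by Proposition \ref{quotient} and put $r=1$. In case (b) embed $X$ into $Z=C(\Delta)$, where $\Delta$ is the Cantor set, and put $r=2$. Let $\G$ be given by Lemma \ref{index}, and let $Y\supseteq X$ be the separable space built from these data in Section 5.

By Proposition \ref{dual}, $Y^*$ is isomorphic to $Z^*\oplus\ell_1$. This is isomorphic to $\ell_1$ in case (a) and to an $L_1$-space in case (b), so $Y$ is an $\LL$-space. By Proposition \ref{weakly}, every operator on $Y$ is of the form $\lambda I+S$ with $S$ weakly compact. In case (a), $S$ is compact by the Schur property of $Y^*$. In case (b), it is compact by Proposition \ref{compact}.
\end{proof}

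All separable reflexive spaces satisfy (a), and all separable Schur spaces satisfy (b). For most classical spaces the restriction to $\LL$-superspaces makes no difference:

\begin{theorem}\label{general}
Suppose that $X$ is separable and either contains $\ell_1$ or has separable dual. Then $X$ embeds into some Banach space with the scalar-plus-compact property if and only if it satisfies (a) or (b).
\end{theorem}

\begin{proof}
Combine Theorem \ref{main} with parts (1) and (2) of Proposition \ref{obstructions}.
\end{proof}

For example, every operator from $C([0,1])$ into $\ell_p$ is compact exactly when $p<2$ (see \cite{R}). Hence each $\ell_p$, $1\leq p<\infty$, embeds into a space with the scalar-plus-compact property, while $\ell_1\oplus\ell_p$ does so if and only if $p<2$. Theorem \ref{general} leaves out the separable spaces which have nonseparable dual and do not contain $\ell_1$. In particular, we do not answer the following:

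\begin{question}
Does the James tree space embed into a Banach space with the scalar-plus-compact property? By Theorem \ref{main}, such a space cannot be an $\LL$-space.
\end{question}

We now describe the proof and its sources. We use the Bourgain--Delbaen method \cite{BD}, with coordinates arranged in weighted chains as in \cite{AH}. As in \cite{FOS, seven}, the new coordinates are defined by functionals which annihilate $X$. The coding goes back to Maurey and Rosenthal \cite{MR}, and the vectors of prescribed weight to \cite{S, GM}. An argument of this kind shows that $T-\lambda I$ sends certain sequences close to $X$. One is then left with operators into $X$, and these need not be weakly compact when $X$ is, say, itself an $\LL$-space.

Two ingredients deal with this. The first is that $X$ can be placed in a space $Z$ which is rich in $c_0$-sequences, without losing the separability of the dual. In Section 3 we show that every space with separable dual embeds into a quotient of $C(L)$ for a countable compact $L$. The proof rests on an approximation lemma which is essentially due to Zippin \cite{Z}. It also recovers the embedding into a predual of $\ell_1$ proved in \cite{FOS}.

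The second ingredient is a restriction on the coefficients of the chains. It makes the lifts of $c_0$-sequences behave like the basis of $c_0$ for longer than any seminormalized sequence in $X$ can, in the sense of Bourgain's index \cite{B}. Section 4 supplies the coefficients, which are relatives of the repeated averages of \cite{AMT}. Bourgain--Delbaen spaces with $c_0$-like asymptotic behaviour appeared earlier in \cite{AGM, AM}. In case (b) the role of $c_0$ is taken by $\ell_2$.

Section 5 contains the construction and Section 6 the analysis of operators. We work with sequences supported on mutually incomparable parts of the tree of chains. For them the upper estimates follow from H\"older's inequality, and no estimate from \cite{AH} or \cite{seven} is needed. Section 7 proves necessity.

\begin{remark}
By \cite{OS}, one separable reflexive space contains all separable uniformly convex spaces. So a single predual of $\ell_1$ with the scalar-plus-compact property contains all of them. As noted in \cite{KS}, it follows from \cite{B} that no separable indecomposable space contains all separable reflexive spaces.
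\end{remark}

\section{Notation and terminology}

Banach spaces are real, operators are bounded and linear, and embeddings are isomorphic. We put $\N=\{1,2,\dots\}$ and $\Delta=\{-1,1\}^\N$. The Walsh functions on $\Delta$ are $\chi_F(s)=\prod_{k\in F}s_k$ for finite $F\subseteq\N$, and $\hat f(F)$ denotes the corresponding coefficient of $f\in C(\Delta)$. By Milutin's theorem, $C([0,1])$ may be replaced by $C(\Delta)$ in (b).

A space is an \emph{$\LL$-space} if for some $C$ each of its finite dimensional subspaces lies in a subspace $C$-isomorphic to some $\ell_\infty^n$. A space $Z$ has \emph{property (V)} if a bounded set $\K\subseteq Z^*$ is relatively weakly compact whenever the terms of every weakly unconditionally Cauchy series in $Z$ tend to zero uniformly on $\K$.

A family $\G$ of finite subsets of $\N$ is \emph{regular} if it contains the singletons, is closed under subsets, is compact in $\{0,1\}^\N$, and is spreading. The last condition means that $\{k_1<\dots<k_d\}\in\G$ and $l_i\geq k_i$ imply $\{l_1<\dots<l_d\}\in\G$. We write $G<G'$ when $\max G<\min G'$. Throughout, $r\in\{1,2\}$, and $r'\in\{\infty,2\}$ is the conjugate exponent.

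Besides textbook results, for which we refer to \cite{AK, D}, we use the following.
\begin{enumerate}[(F1)]
\item Quotients of spaces $C(K)$ have property (V). Every operator from $C(K)$ into a space not containing $c_0$ is weakly compact \cite{P}.
\item A space whose dual is isomorphic to an $L_1$-space is an $\LL$-space \cite{LR}. A separable $\LL$-space not containing $\ell_1$ has separable dual \cite{H, St}.
\item If $L$ is a countable compact space, then every infinite dimensional closed subspace of $C(L)$ contains $c_0$ \cite{PS}.
\item A closed well-founded tree on a Polish space has countable rank \cite[31.1]{Ke}. There are regular families whose rank, as trees under end-extension, exceeds any given countable ordinal \cite{AA}.
\item A relatively weakly compact set of measures is a uniformly integrable subset of $L_1(\mu)$ for some probability $\mu$ \cite{DU}.
\end{enumerate}

\section{Quotients of $C(L)$ for countable $L$}

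\begin{lemma}\label{zippin}
Suppose that $X\subseteq C(\Delta)$ has separable dual and $\varepsilon>0$. Then there are a countable compact Hausdorff space $L$ and a continuous surjection $\pi:\Delta\to L$ such that for every $x\in X$ there is $g\in C(L)$ with $\|x-g\circ\pi\|\leq\varepsilon\|x\|$.
\end{lemma}

\begin{proof}
Put $\rho(s,t)=\sup_{x\in B_X}|x(s)-x(t)|$. Closed $\rho$-balls are closed in $\Delta$. Since $X^*$ is separable, countably many such balls of radius $\varepsilon/4$ cover $\Delta$. By the Baire theorem, every nonempty closed subset of $\Delta$ has a nonempty relatively clopen subset of $\rho$-diameter at most $\varepsilon/2$.

Remove such sets one after another, transfinitely. The process stops at a countable ordinal and partitions $\Delta$ into countably many closed sets. Enumerate them, and cut the $n$-th one into finitely many closed pieces of diameter at most $1/n$ in the usual metric. The resulting partition defines a closed equivalence relation, because its classes are closed and their diameters tend to zero. Let $\pi:\Delta\to L$ be the quotient map.

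Let $x\in B_X$, and pick a point $s_l$ in the fibre over each $l\in L$. As $\pi$ is a closed map, $l$ has a neighbourhood over which $|x-x(s_l)|<\varepsilon$. A partition of unity subordinate to finitely many of these neighbourhoods glues the constants $x(s_l)$ into the required $g$.
\end{proof}

\begin{proposition}\label{quotient}
Every Banach space $X$ with separable dual embeds into a quotient $Z$ of $C(L)$, for some countable compact $L$, such that $Z^*\oplus\ell_1$ is isomorphic to $\ell_1$. In particular, $Z$ is separable and has property (V).
\end{proposition}

\begin{proof}
Assume that $X\subseteq C(\Delta)$. For $n\geq0$ let $\pi_n$ be given by Lemma \ref{zippin} for $\varepsilon=4^{-n}$. Let $A_n$ consist of the continuous functions which factor through $(\pi_0,\dots,\pi_n)$. Then $A_n\subseteq A_{n+1}$, and $A_n$ is isometric to $C(L_n)$ for a countable compact $L_n$. The space $E=(\bigoplus_{n\geq 0}A_n)_{c_0}$ is complemented in $C(L)$, where $L$ is the one-point compactification of the disjoint union of the $L_n$. Also $E^*=\ell_1$.

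Define $Q:E\to C(\Delta)$ by $Q((u_n))=\sum2^{-n}u_n$, and let $Z$ be the range of $Q$ with the norm of $E/\ker Q$. Given $x\in X$, choose $a_n\in A_n$ with $\|x-a_n\|\leq4^{-n}\|x\|$. Put $u_0=a_0$ and $u_n=2^n(a_n-a_{n-1})$. Then $\|u_n\|\leq5\cdot2^{-n}\|x\|$ and $Q((u_n))=x$. Hence $X\subseteq Z$ and $\|x\|/2\leq\|x\|_Z\leq5\|x\|$.

The map $(v_n)\mapsto(v_n-2v_{n-1})$, where $v_{-1}=0$, is an isomorphism of $E$ onto $\ker Q$. Indeed, its inverse is given by
$$v_n=\sum_{k\leq n}2^{n-k}u_k=-\sum_{k>n}2^{n-k}u_k.$$
The first sum shows that $v_n\in A_n$, and the second that $\|v_n\|\leq\sup_{k>n}\|u_k\|$. So $(\ker Q)^*$ is isomorphic to $\ell_1$. By the lifting property of $\ell_1$, the restriction map $E^*\to(\ker Q)^*$ has a right inverse. Its kernel is $Z^*$, so $\ell_1=E^*$ is isomorphic to $Z^*\oplus\ell_1$.
\end{proof}

\section{Regular families}

\begin{lemma}\label{index}
Let $X$ be separable. Suppose that either $r=1$ and $X$ does not contain $c_0$, or $r=2$ and every operator from $C(\Delta)$ into $X$ is compact. Then there is a regular family $\G$, containing sets of all finite sizes, such that every sequence $(x_k)$ in $X$ which for some $C$ satisfies
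\begin{equation}\label{upper}
\Big\|\sum_{k\in G}\lambda_kx_k\Big\|\leq C\|(\lambda_k)_{k\in G}\|_{r'}\quad\text{for all $G\in\G$ and all scalars $\lambda_k$}
\end{equation}
is norm null.
\end{lemma}

\begin{proof}
For $C\in\N$ let $\mathcal T_C$ be the closed tree of all finite sequences $(x_1,\dots,x_n)$ in $X$ such that $\|x_k\|\geq1$ and $\|\sum\lambda_kx_k\|\leq C\|\lambda\|_{r'}$ for all $\lambda$. If $r=1$, an infinite branch yields a copy of $c_0$ by the Bessaga--Pe\l czy\'nski theorem. If $r=2$, it yields the noncompact operator $f\mapsto\sum\hat f(\{k\})x_k$ on $C(\Delta)$. So all these trees are well-founded. By (F4), there is a regular $\G$ whose rank is infinite and exceeds the ranks of all $\mathcal T_C$.

Since $\G$ is spreading, \eqref{upper} passes to subsequences. If a sequence satisfying \eqref{upper} is not null, we may therefore assume after scaling that $\|x_k\|\geq1$ for all $k$. Then $G\mapsto(x_k)_{k\in G}$ maps $\G$ into some $\mathcal T_C$ and preserves proper extensions. This contradicts the choice of $\G$.
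\end{proof}

\begin{lemma}\label{coefficients}
Suppose that $\G$ is regular, $(P_k)$ is a strictly increasing sequence in $\N$, $M\subseteq\N$ is infinite and $n\in\N$. Then there are finite sets $G_1<\dots<G_n$ in $M$, and numbers $\beta_k>0$ and $\alpha_k\in[0,1]\cap2^{-P_k}\mathbb Z$ for $k\in\bigcup G_i$, such that
\begin{enumerate}
\item $\{P_k:k\in G_i\}\in\G$ and $\sum_{k\in G_i}\beta_k=1$ for each $i\leq n$;
\item $0\leq\frac12\beta_k^{1/r}-\alpha_k\leq2^{-k}$ for each $k$;
\item $\sum\{\alpha_k^r:P_k\in G\}\leq1$ for each $G\in\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
On finitely supported vectors consider the norm $\|b\|_\G=\max_{G\in\G}\sum_{p\in G}|b(p)|$. It is equivalent to the norm of the function $G\mapsto\sum_{p\in G}b(p)$ in $C(\G)$. By (F3) and James's theorem on the nondistortion of $c_0$, there are successive normalized vectors $b_1,\dots,b_n$, supported in $\{P_k:k\in M\}$, with $\|\sum b_i\|_\G\leq2$.

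Choose $G_i$ so that $\{P_k:k\in G_i\}$ is a member of $\G$ which lies in the support of $b_i$ and attains its norm. For $k\in G_i$ put $\beta_k=|b_i(P_k)|$, and let $\alpha_k$ be the largest multiple of $2^{-P_k}$ not exceeding $\frac12\beta_k^{1/r}$. Then (1) and (2) hold, and the sum in (3) is at most $2^{-r}\|\sum b_i\|_\G\leq1$.
\end{proof}

\section{The construction}

In this section and the next we fix a separable space $Z$ with property (V), a closed subspace $X\subseteq Z$, and $r$ and $\G$ as in Lemma \ref{index}. Fix finite dimensional subspaces $\{0\}=Z_0\subseteq Z_1\subseteq\cdots$ such that $\bigcup Z_n$ is dense in $Z$ and $X\cap\bigcup Z_n$ is dense in $X$.

Put $m_1=16$ and $m_{j+1}=m_j^2$. Then
$$\sum_j\frac1{m_j}\leq\frac18,\qquad\sum_{j\geq h}\frac1{m_j}\leq\frac2{m_h},\qquad\sum_{j\geq h}\frac1{\sqrt{m_j}}\leq\frac2{\sqrt{m_h}}.$$
By recursion on $h$, choose first $s_h\in[1/2,1)$ such that $n_j^{1-s_h}\leq2$ for all $j<h$, and then $n_h\in\N$ such that $n_h^{1-s_h}\geq m_h^2$. In particular $n_h\geq m_h^4$. Since $1/(1-s_h)\geq r$, H\"older's inequality gives, for any numbers $N_t\geq0$,
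\begin{equation}\label{holder}
\sum_tc_tN_t^{s_h}\leq2\Big(\sum_tN_t\Big)^{s_h}\quad\text{if $0\leq c_t\leq1$, $\sum_tc_t^r\leq n_j$ and $j<h$.}
\end{equation}

\subsection{Chains and the space $Y$}

We define by recursion finite sets $\emptyset=\Gamma_0\subseteq\Gamma_1\subseteq\cdots$, with union $\Gamma$. The elements of $\Gamma_n\setminus\Gamma_{n-1}$ are the \emph{chains of rank $n$}. A chain is a finite sequence of \emph{steps} $(p,j,a,f)$, where $p$ is the \emph{position}, $j$ the \emph{weight} and $a$ the \emph{coefficient}. The empty sequence has rank $0$, and we put $e_\emptyset^*=0$ and $y(\emptyset)=0$. Otherwise $e_\gamma^*(y)=y(\gamma)$ denotes a coordinate functional.

Let $W_n=X^\perp\oplus_1\ell_1(\Gamma_n)$, where $X^\perp\subseteq Z^*$. Its elements act on $Z\times\R^\Gamma$. Each chain $\gamma$ of rank $n$ will receive a functional $c_\gamma^*\in W_{n-1}$ and a code $\sigma(\gamma)>n$, with $\sigma:\Gamma\to\N$ injective.

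For $v\in Z_q\oplus_\infty\ell_\infty(\Gamma_q)$, let $i_qv$ be the unique $y\in Z\times\R^\Gamma$ which extends $v$ and satisfies
$$y(\gamma)=c_\gamma^*(y)\quad\text{whenever $\rk\gamma>q$.}$$
Let $Y_q$ be the range of $i_q$, so that $Y_q\subseteq Y_{q+1}$. For $p<n$, whether a functional in $W_{n-1}$ vanishes on $Y_p$ depends only on the first $n-1$ stages of the recursion.

At stage $n$, first choose a finite symmetric subset $D_n$ of the unit ball of $W_{n-1}$, containing all earlier $D_k$, with the following property:
\begin{enumerate}
\item[(D)] If $p<n$ and $\varphi$ in the unit ball of $W_{n-1}$ vanishes on $Y_p$, then some $f\in D_n$ vanishes on $Y_p$ and is within $1/n$ of $\varphi$ on the unit ball of $Z_n\oplus_\infty\ell_\infty(\Gamma_{n-1})$.
\end{enumerate}
The chains of rank $n$ are all sequences $\gamma=\xi^\frown(n,j,a,f)$, where $\xi\in\Gamma_{n-1}\cup\{\emptyset\}$, such that:
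\begin{enumerate}[(C1)]
\item $1\leq j\leq n$, $a\in[0,1]\cap2^{-n}\mathbb Z$, and $f\in D_n$ vanishes on $Y_{\rk\xi}$.
\item If $\xi\neq\emptyset$, then $j$ is the weight of the last step of $\xi$, or $j=\sigma(\xi)$.
\item The number of distinct weights in $\gamma$ is at most the weight of its first step.
\item The positions of the steps of $\gamma$ of weight $j$ are covered by $n_j$ members of $\G$.
\item For each $G\in\G$, the $r$-th powers of the coefficients of those steps of $\gamma$ which have weight $j$ and position in $G$ add up to at most $1$.
\end{enumerate}
For such $\gamma$ put
$$c_\gamma^*=e_\xi^*+\frac a{m_j}f.$$
Extend $\sigma$ to the new chains. This completes the recursion.

We denote the steps of a chain $\gamma$ by $(p_t,j_t,a_t,f_t)$ and put $p_0=0$. We write $\gamma|t$ for the sequence of its first $t$ steps, and $\xi\preceq\gamma$ if $\xi$ is an initial segment of $\gamma$. By (C1) and (C2), the weights $j_t$ are nondecreasing. By (C4) and (C5),
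\begin{equation}\label{mass}
\sum\{a_t^r:j_t=j\}\leq n_j\quad\text{for every $j$.}
\end{equation}
The tree $(\Gamma,\preceq)$ has no infinite branch. Indeed, by (C3) some weight would occur infinitely often on such a branch, which contradicts (C4) and the compactness of $\G$.

\begin{lemma}\label{extension}
We have $\|i_qv\|\leq2\|v\|$ in $Z\oplus_\infty\ell_\infty(\Gamma)$. If $y\in Y_q$, $\gamma\in\Gamma$ and $p_{t-1}\leq q<p_t$, then
\begin{equation}\label{onestep}
y(\gamma)=y(\gamma|(t-1))+\frac{a_t}{m_{j_t}}f_t(y).
\end{equation}
\end{lemma}

\begin{proof}
The functionals of all steps after the $t$-th vanish on $Y_q$. So $y(\gamma)=y(\gamma|t)$, which is \eqref{onestep}. Now let $y=i_qv$ with $\|v\|\leq1$. By induction on the rank, \eqref{onestep} gives $|y(\gamma)|\leq1+2/m_1\leq2$.
\end{proof}

\begin{definition}
$Y$ is the closure of $\bigcup_qY_q$ in $Z\oplus_\infty\ell_\infty(\Gamma)$.
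\end{definition}

All $c_\gamma^*$ vanish on $X\times\{0\}$, so $i_q(x,0)=(x,0)$ for $x\in X\cap Z_q$. Thus $Y$ contains $X\times\{0\}$, which we identify with $X$. We write $X^\circ$ for its annihilator in $Y^*$.

\subsection{Standard sequences}

\begin{definition}
A sequence $x_k=i_{q_k}(z_k,u_k)$, where $1\leq q_1<q_2<\cdots$, is \emph{standard} if
\begin{enumerate}
\item $\|\sum\lambda_kz_k\|\leq\max|\lambda_k|$ for all finitely supported $(\lambda_k)$;
\item $\sum_k\max_{\xi\preceq\gamma}|u_k(\xi)|\leq1$ for every $\gamma\in\Gamma$, where $u_k$ is taken to be zero outside $\Gamma_{q_k}$.
\end{enumerate}
A nonempty finite set $G\subseteq\N$ is \emph{admissible} for this sequence if $\{q_k:k\in G,\ k>\min G\}\in\G$.
\end{definition}

The terms of a standard sequence have norm at most $2$, and its subsequences are standard. Nonempty members of $\G$ are admissible, since $q_k\geq k$.

For a finite sum $x=\sum\lambda_kx_k$ and an interval $I\subseteq\N$, put $x_I=\sum_{k\in I}\lambda_kx_k$. When a chain $\gamma$ is given, put
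$$I_t=\{k\in I:p_{t-1}\leq q_k<p_t\}.$$
The $Z$-coordinate of $x_I$ has norm at most $\max|\lambda_k|$. For the other coordinates we have
\begin{equation}\label{evaluation}
\Big|x_I(\gamma)-\sum_t\frac{a_t}{m_{j_t}}f_t(x_{I_t})\Big|\leq\max|\lambda_k|.
\end{equation}
Indeed, if $q_k\geq\rk\gamma$, then $x_k(\gamma)=u_k(\gamma)$. Otherwise \eqref{onestep} applies to $x_k$, and its first term is $u_k(\gamma|(t-1))$. Now use condition (2).

\begin{lemma}\label{admissible}
Let $(x_k)$ be standard and let $G$ be admissible.
\begin{enumerate}
\item For every chain $\gamma$, interval $I$ and weight $j$, we have $\sum\{a_t^r:j_t=j,\ I_t\cap G\neq\emptyset\}\leq2$.
\item $\|\sum_{k\in G}\lambda_kx_k\|\leq2\|(\lambda_k)_{k\in G}\|_{r'}$ for all scalars $\lambda_k$.
\end{enumerate}
Moreover, $(x_k)$ is weakly null.
\end{lemma}

\begin{proof}
(1) Let $t_1<\dots<t_d$ be the steps in question, and pick $k_i\in I_{t_i}\cap G$. Then $\{q_{k_2},\dots,q_{k_d}\}\in\G$ and $q_{k_i}<p_{t_i}$. So $\{p_{t_2},\dots,p_{t_d}\}\in\G$. Apply (C5) and $a_{t_1}\leq1$.

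(2) Let $c$ be the least constant for which the inequality holds for this $G$. Take $x=\sum_{k\in G}\lambda_kx_k$ with $\|\lambda\|_{r'}\leq1$, and $I=\N$. By (1) and H\"older's inequality, $\sum_{j_t=j}a_t\|x_{I_t}\|\leq2c$ for every chain and every $j$. So \eqref{evaluation} gives $c\leq1+2c/8$, and $c\leq2$.

Finally, every infinite set of indices contains members of $\G$ of all sizes. By (2), the averages of the $x_k$ over these sets tend to zero in norm as the size grows. So $(x_k)$ is weakly null.
\end{proof}

\subsection{The dual space}

We call a bounded set $\K\subseteq Y^*$ \emph{small} if every standard sequence tends to zero uniformly on $\K$. By Lemma \ref{admissible}, singletons are small.

\begin{lemma}\label{tails}
If $\K$ is small, then
$$\varepsilon_n=\sup\{|\varphi(i_q(0,u))|:\varphi\in\K,\ q\geq n,\ \|u\|\leq1,\ u|\Gamma_n=0\}$$
tends to zero.
\end{lemma}

\begin{proof}
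Suppose not. Then there are $\delta>0$, functionals $\varphi_k\in\K$, integers $0=q_0<q_1<\cdots$ and vectors $u_k$ in the unit ball of $\ell_\infty(\Gamma_{q_k})$ such that $u_k|\Gamma_{q_{k-1}}=0$ and $\varphi_k(i_{q_k}(0,u_k))>2\delta$. Let $\mu_k\in\ell_1(\Gamma_{q_k})$ represent $u\mapsto\varphi_k(i_{q_k}(0,u))$. The sequence $(\mu_k)$ is bounded.

Identify each element of $\Gamma\cup\{\emptyset\}$ with the set of its nonempty initial segments. As there are no infinite branches, this makes $\Gamma\cup\{\emptyset\}$ a countable compact subset of $\{0,1\}^\Gamma$. We may assume that the measures $|\mu_k|$ converge weak$^*$ to a measure $\nu$ on it. Choose $n$ with $\nu(\Gamma\setminus\Gamma_n)<\delta$.

Let $B_q$ be the set of chains having an initial segment with rank in $(n,q]$. It is clopen and disjoint from $\Gamma_n$, so $\lim_k|\mu_k|(B_q)<\delta$ for each $q$. After passing to a subsequence, we have $u_k|\Gamma_n=0$ and $|\mu_k|(B_{q_{k-1}})<\delta$ for all $k$. Let $u_k'$ be obtained from $u_k$ by changing its values on $B_{q_{k-1}}$ to zero.

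If $k<l$, then the support of $u_k'$ has ranks in $(n,q_{l-1}]$. The support of $u_l'$ has larger ranks and misses $B_{q_{l-1}}$. So no element of one support is comparable with an element of the other. Hence $x_k=i_{q_k}(0,u_k')$ is standard. But $\varphi_k(x_k)>\delta$, a contradiction.
\end{proof}

\begin{proposition}\label{dual}
Every $\varphi\in Y^*$ is given by a unique element $(z^*,b)$ of $Z^*\oplus_1\ell_1(\Gamma)$. The norm $\|\varphi\|_1$ of this element satisfies $\|\varphi\|\leq\|\varphi\|_1\leq2\|\varphi\|$. Small sets are relatively weakly compact.
\end{proposition}

\begin{proof}
Let $\K$ be small and $\varphi\in\K$. Define $b_n\in\ell_1(\Gamma_n)$ by $b_n(u)=\varphi(i_n(0,u))$. For $q>n$ and $u\in\ell_\infty(\Gamma_q)$ we have
$$i_q(0,u)-i_n(0,u|\Gamma_n)=i_q(0,u'),$$
where $u'|\Gamma_n=0$ and $\|u'\|\leq3\|u\|$. So $\|b_q-b_n\|\leq3\varepsilon_n$. Thus $(b_n)$ converges to some $b\in\ell_1(\Gamma)$, uniformly for $\varphi\in\K$. It follows that these limits form a relatively norm compact set.

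The functional $\varphi-b$ vanishes on all vectors $i_q(0,u)$. Therefore $z^*(z)=(\varphi-b)(i_q(z,0))$, for $z\in Z_q$, does not depend on $q$ and defines an element of $Z^*$. Then $(z^*,b)$ represents $\varphi$. Since singletons are small, every functional has such a representation. Testing on the vectors $i_q(z,u)$ and letting $q\to\infty$ gives $\|z^*\|+\|b\|\leq2\|\varphi\|$. This also gives uniqueness.

It remains to see that the components $z^*$ of the elements of $\K$ form a relatively weakly compact set. If they do not, property (V) gives $\delta>0$, elements $(z_k^*,b^k)\in\K$ and a weakly unconditionally Cauchy series $\sum z_k$ with $z_k^*(z_k)>2\delta$. After a summable perturbation and a scaling, we may assume that $z_k\in\bigcup Z_q$ and $\|\sum\lambda_kz_k\|\leq\max|\lambda_k|$. Put $x_k=i_{q_k}(z_k,0)$, with $q_k$ increasing so fast that $|b^k(x_k)|<\delta$. This is a standard sequence which does not tend to zero uniformly on $\K$, a contradiction.
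\end{proof}

\begin{lemma}\label{approximation}
Suppose that $(\varphi_k)$ is a weak$^*$ null sequence in $X^\circ$ with $\|\varphi_k\|\leq1/4$. Let $p\geq0$ and $\varepsilon>0$. For all sufficiently large $k$ and every finite $F\subseteq Y$, there is $f\in\bigcup D_n$ which vanishes on $Y_p$ and satisfies $|f(y)-\varphi_k(y)|\leq\varepsilon\|y\|$ for $y\in F$.
\end{lemma}

\begin{proof}
Since $X$ has finite codimension in $X+Y_p$, the restrictions of the $\varphi_k$ to $X+Y_p$ are norm null. So for large $k$ there is $\varphi$ vanishing on $X+Y_p$ with $\|\varphi-\varphi_k\|<\min(\varepsilon/2,1/4)$.

By Proposition \ref{dual}, $\bigcup W_n$ is dense in $X^\circ$. A dense subspace meets every closed subspace of finite codimension in a dense set, so we may take $\varphi\in\bigcup W_n$. As $\|\varphi\|_1\leq1$, property (D) gives elements of $\bigcup D_n$ which vanish on $Y_p$ and converge to $\varphi$ pointwise on $Y$.
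\end{proof}

\section{Operators on $Y$}

\subsection{Vectors of a given weight}

Let $(x_k)$ be standard. A \emph{vector of weight $h$} is a vector
$$w=\frac{m_h}{n_h}\,x,\qquad x=\sum_{i=1}^{n_h}\sum_{k\in G_i}\lambda_kx_k,$$
where $G_1<\dots<G_{n_h}$ are admissible and $\|(\lambda_k)_{k\in G_i}\|_{r'}\leq1$ for each $i$.

We shall use the following count twice. Suppose that an interval $I$ meets $N\geq1$ members of a family of successive sets, and that its disjoint subintervals $I_t$ meet $N_t$ members. Then
\begin{equation}\label{count}
\sum\{N_t:N_t\geq2\}\leq2\sum\{N_t-1:N_t\geq2\}\leq2N.
\end{equation}

\begin{lemma}\label{exact}
Let $w$ be a vector of weight $h$ and let $I$ be an interval. Then $\|w_I\|\leq72$. If $H$ is a nonempty set of steps of weight $j$ of some chain, then
\begin{enumerate}
\item $\sum_{t\in H}a_t\|w_{I_t}\|\leq8m_h$;
\item $\sum_{t\in H}a_t\|w_{I_t}\|\leq152/m_h+72\max_{t\in H}a_t\leq82$, provided that $j<h$.
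\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ and $N_t$ be the numbers of sets $G_i$ met by $I$ and $I_t$. We may assume that $N\geq1$. By Lemma \ref{admissible}, $\|x_I\|\leq2N$. Put $s=s_h$ and $\psi(N)=N^s+N/m_h$. Let $c$ be the least constant such that $\|x_I\|\leq c\psi(N)$ for all intervals $I$.

Let $H_i$ consist of those $t\in H$ for which $I_t$ meets $G_i$ and none of the other sets. Put $b_i=(\sum_{t\in H_i}a_t^r)^{1/r}$ and $H'=\{t\in H:N_t\geq2\}$. At most $N$ of the $b_i$ are nonzero, and $\sum b_i^r\leq n_j$ by \eqref{mass}. By Lemma \ref{admissible} and H\"older's inequality, $b_i\leq2$ and
\begin{equation}\label{crude}
\sum_{t\in H}a_t\|x_{I_t}\|\leq2\sum_ib_i+\sum_{t\in H'}a_t\|x_{I_t}\|\leq8N,
\end{equation}
where the last inequality uses \eqref{count}.

If $j<h$, then \eqref{holder} applied to the numbers $b_i/2$ gives $\sum b_i\leq4N^s$. Applied to the $a_t$, it gives $\sum_{t\in H'}a_tN_t^s\leq4N^s$. So in this case the first inequality of \eqref{crude} yields
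\begin{equation}\label{fine}
\sum_{t\in H}a_t\|x_{I_t}\|\leq(8+4c)N^s+\frac{2cN}{m_h}\max_{t\in H}a_t\leq(8+4c)\psi(N).
\end{equation}

In \eqref{evaluation}, use \eqref{fine} for the weights $j<h$ and \eqref{crude} for the weights $j\geq h$. We obtain
$$\|x_I\|\leq1+\frac{8+4c}8\psi(N)+\frac{16N}{m_h}\leq\Big(18+\frac c2\Big)\psi(N).$$
Hence $c\leq36$. All the assertions now follow on multiplying by $m_h/n_h$, because $N\leq n_h$ and $m_hn_h^{s-1}\leq1/m_h$.
\end{proof}

\subsection{Operators modulo weakly compact operators}

Fix an operator $T$ on $Y$. Let $\Lambda\subseteq\R^2$ be the set of all limits of convergent sequences $(\varphi_k(x_k),\varphi_k(Tx_k))$, where $(x_k)$ is standard and $(\varphi_k)$ is bounded in $X^\circ$. The set $\Lambda$ is closed under multiplication by scalars.

\begin{lemma}\label{line}
If $(A,B)\in\Lambda$ and $(-A,B')\in\Lambda$, then $B+B'=0$.
\end{lemma}

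\begin{proof}
\noindent{\bf Step 1. Preparing the sequences.}
Take witnesses for the two points. Standard sequences and their images under $T$ are weakly null. So, by passing to subsequences and subtracting weak$^*$ limits, we may assume that both sequences of functionals are weak$^*$ null.

Interlace subsequences of the two witnesses so that the ranks $q_k$ increase. Halve the vectors and double the functionals. This gives one standard sequence $(x_k)$ and one weak$^*$ null sequence $(\varphi_k)$, whose odd terms witness $(A,B)$ and whose even terms witness $(-A,B')$. By scaling both points we may assume that $\|\varphi_k\|\leq1/4$, and hence $|A|\leq1/2$. Put $(A_k,B_k)=(A,B)$ for odd $k$ and $(A_k,B_k)=(-A,B')$ for even $k$.

We pass recursively to a further subsequence, preserving parities. Along with it we choose integers $0=P_0<P_1<\cdots$, functionals $g_k\in D_{P_k}$ vanishing on $Y_{P_{k-1}}$, and vectors $y_k\in Y_{P_k-1}$. We require that $P_{k-1}\leq q_k<P_k$ and that each of the numbers
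\begin{equation}\label{errors}
|g_k(x_k)-A_k|,\quad|g_k(y_k)-B_k|,\quad\|Tx_k-y_k\|,\quad|y_k(\xi)|\ \ (\xi\in\Gamma_{P_{k-1}})
\end{equation}
is at most $2^{-k}$. Given $P_{k-1}$, we take $x_k$ far enough along the sequence, using that the images under $T$ are weakly null. Then we approximate $Tx_k$ by $y_k\in\bigcup Y_q$, obtain $g_k$ from Lemma \ref{approximation}, and finally take $P_k$ large.

Since $P_k\leq q_l$ for $k<l$, a nonempty set $G$ is admissible whenever $\{P_k:k\in G\}\in\G$.

\vskip 6pt
\noindent{\bf Step 2. A vector with a large image.}
Fix $J\in\N$ and an even $L\in\N$. Put $h_1=\max(J,L)$ and $\eta_0=\emptyset$.

Suppose that $h_l$ and $\eta_{l-1}$ are defined, where $l\leq L$. Let $M$ consist of the integers which have the parity of $l$ and exceed both $h_l$ and all indices used so far. Apply Lemma \ref{coefficients} with this $M$ and $n=n_{h_l}$, and let $E_l$ be the union of the resulting sets $G_i$. Form $\eta_l$ by appending to $\eta_{l-1}$ the steps $(P_k,h_l,\alpha_k,g_k)$ for $k\in E_l$, in increasing order. Conditions (C1)--(C5) hold at each step, so $\eta_l$ is a chain. Put $h_{l+1}=\sigma(\eta_l)$.

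For $k\in E_l$ put
$$\lambda_k=\frac{m_{h_l}}{n_{h_l}}\beta_k^{1/r'},\qquad\tau_k=\frac{\alpha_k\lambda_k}{m_{h_l}}.$$
Both numbers lie in $[0,1]$, and $w_l=\sum_{k\in E_l}\lambda_kx_k$ is a vector of weight $h_l$. Moreover, $\tau_k$ is within $2^{-k}$ of $\beta_k/(2n_{h_l})$, so
\begin{equation}\label{half}
\Big|\sum_{k\in E_l}\tau_k-\frac12\Big|\leq\sum_{k\in E_l}2^{-k}.
\end{equation}

Let $v=w_1+\dots+w_L$. Formula \eqref{onestep}, applied to $y_k$ with $q=P_k-1$, together with \eqref{errors} gives
$$|\lambda_k(Tx_k)(\eta_L)-\tau_kB_k|\leq3\cdot2^{-k}.$$
Summing over $k$ and using \eqref{half}, we get
\begin{equation}\label{lower}
\|Tv\|\geq\frac L4|B+B'|-3-|B|-|B'|.
\end{equation}

\vskip 6pt
\noindent{\bf Step 3. The norm of $v$.}
Now let $N$ and $N_t$ count the sets $E_l$ met by $I$ and $I_t$. Put $s=s_J$ and $\psi(N)=N^s+N/\sqrt{m_J}$. Let $c$ be the least constant such that $\|v_I\|\leq c\psi(N)$ for all intervals $I$. We show that $c\leq1002$.

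Fix $I$ with $N\geq1$ and a chain $\gamma$. Say that a step $t$ is \emph{inside $l$} if $N_t=1$ and $I_t$ meets $E_l$. For such a step, $v_{I_t}=(w_l)_{I_t}$. We split the sum $\sum_ta_tf_t(v_{I_t})/m_{j_t}$ into five parts and bound their absolute values.

(i) \emph{Steps with $N_t\geq2$ and $j_t<J$.} By \eqref{holder}, \eqref{mass} and \eqref{count}, those of weight $j$ contribute at most
$$\frac c{m_j}\Big(4N^s+\frac{2N}{\sqrt{m_J}}\Big)\leq\frac{4c}{m_j}\psi(N).$$
The total is at most $c\psi(N)/2$.

(ii) \emph{Steps with $N_t\geq2$ and $j_t\geq J$.} Here $\|v_{I_t}\|\leq72N_t$. By \eqref{count}, the total is at most $\sum_{j\geq J}144N/m_j\leq288\psi(N)$.

(iii) \emph{Steps inside some $l$ with $j_t<J$.} Fix $j<J$, and let $c_l$ be the largest coefficient of a step of weight $j$ inside $l$, or zero if there is none. By \eqref{mass} and \eqref{holder}, $\sum c_l\leq2N^s$. Since $j<h_l$, Lemma \ref{exact}(2) bounds the contribution of this weight by
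$$\frac1{m_j}\sum_l\Big(\frac{152}{m_{h_l}}+72c_l\Big)\leq\frac{19+144N^s}{m_j}.$$
The total is at most $21\psi(N)$.

(iv) \emph{Steps inside some $l$ with $j_t\geq J$ and $j_t\neq h_l$.} For fixed $l$ and $j$ the contribution is at most $82/\sqrt{m_j}$. If $j<h_l$, this follows from Lemma \ref{exact}(2). If $j>h_l$, it follows from Lemma \ref{exact}(1) and $m_{h_l}\leq\sqrt{m_j}$. The total is at most $164\psi(N)$.

(v) \emph{Steps inside some $l$ with $j_t=h_l$.} By Lemma \ref{exact}(1), each $l$ contributes at most $8$. Suppose that such steps exist for more than one $l$, and let $l^*$ be the largest. Then $h_{l^*}=\sigma(\eta_{l^*-1})$ is a weight of $\gamma$ other than its first. By (C2) and the injectivity of $\sigma$, we have $\eta_{l^*-1}\preceq\gamma$, and all later steps of $\gamma$ have weight at least $h_{l^*}$.

Consequently, if $l<l^*$ and $E_l\subseteq I$, then the contribution of $l$ is exactly $\sum_{k\in E_l}\tau_kg_k(x_k)$. By \eqref{errors} and \eqref{half}, it is within $2\sum_{k\in E_l}2^{-k}$ of $(-1)^{l+1}A/2$. These values of $l$ form an interval, so together they contribute at most $|A|/2+2$. There remain $l^*$ and at most two values of $l$ at the ends of $I$. The total is at most $27$.

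Adding these bounds and using \eqref{evaluation}, we obtain $c\leq c/2+501$, as required.

\vskip 6pt
Thus $\|v\|\leq1002(L^{s_J}+L/\sqrt{m_J})$. Compare this with \eqref{lower}, divide by $L$ and let $L\to\infty$. We get $|B+B'|\leq4008\|T\|/\sqrt{m_J}$. Since $J$ was arbitrary, $B+B'=0$.
\end{proof}

\begin{proposition}\label{weakly}
For every operator $T$ on $Y$ there is $\lambda\in\R$ such that $T-\lambda I$ is weakly compact.
\end{proposition}

\begin{proof}
By Lemma \ref{line}, two points of $\Lambda$ with the same first coordinate coincide. As $\Lambda$ is closed under scalar multiples, it is contained in $\{(A,\lambda A):A\in\R\}$ for some $\lambda$. Put $S=T-\lambda I$, and let $(x_k)$ be standard.

Choose $\varphi_k$ in the unit ball of $X^\circ$ with $\varphi_k(Sx_k)=\dist(Sx_k,X)$. By the choice of $\lambda$, the only cluster point of these numbers is zero. So $\dist(Sx_k,X)\to0$.

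Every subsequence of $(Sx_k)$ therefore has a further subsequence which is a summable perturbation of a sequence in $X$. By Lemma \ref{admissible}(2), the latter sequence satisfies \eqref{upper}, and so it is norm null by the choice of $\G$. It follows that $\|Sx_k\|\to0$.

Thus $S^*[B_{Y^*}]$ is small. By Proposition \ref{dual} and Gantmacher's theorem, $S$ is weakly compact.
\end{proof}

\subsection{Weakly compact operators in case (b)}

\begin{proposition}\label{compact}
Suppose that $Z=C(\Delta)$, $r=2$, and every operator from $C(\Delta)$ into $X$ is compact. Then every weakly compact operator $S$ on $Y$ is compact.
\end{proposition}

\begin{proof}
With the norm $\|\cdot\|_1$, the space $Y^*$ is the space of measures on the disjoint union of $\Delta$ and $\Gamma$. By (F5), the set $\K=\{S^*\varphi:\|\varphi\|_1\leq1\}$ is a uniformly integrable subset of $L_1(\mu)$ for some probability $\mu$. We regard $S^*$ as an operator into $L_1(\mu)$. It is weak$^*$-to-weak continuous.

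\vskip 6pt
\noindent{\bf Step 1. The restriction of $S^*$ to $X^\circ$ is compact.}
Otherwise there is a weak$^*$ null sequence in $X^\circ$ whose image is bounded away from zero. By Lemma \ref{approximation}, there is then $\delta>0$ such that for every $p$ some $f\in\bigcup D_n$ vanishes on $Y_p$ and satisfies $\|S^*f\|_1\geq\delta$.

Put $\Psi(u)=\int\sqrt{1+u^2}\,d\mu$ for $u\in L_1(\mu)$. This function is convex, $1$-Lipschitz and bounded on $\K$. We claim that there is $c>0$ such that
\begin{equation}\label{convex}
\max_\pm\Psi(u\pm tv)\geq\Psi(u)+ct^2\quad\text{for $u,v\in\K$, $\|v\|_1\geq\delta$ and $0\leq t\leq1$.}
\end{equation}
By uniform integrability there is $M$, independent of $u$ and $v$, such that the integral of $|v|$ over the set $\{|u|\leq M,\ |v|\leq M\}$ is at least $\delta/2$. The integral of $v^2$ over this set is then at least $\delta^2/4$. The second derivative of $\sqrt{1+x^2}$ is bounded below on $[-2M,2M]$, so averaging over the two signs gives \eqref{convex}.

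The functionals $d_\gamma^*=e_\gamma^*-c_\gamma^*$ are uniformly bounded, and $d_\gamma^*$ vanishes on $Y_q$ for $q<\rk\gamma$. Hence $S^*d_\gamma^*\to0$ weakly as $\rk\gamma\to\infty$. By the weak lower semicontinuity of $\Psi$,
$$\liminf_{\rk\gamma\to\infty}\Psi(u+S^*d_\gamma^*)\geq\Psi(u).$$
As $\Psi$ is Lipschitz, this holds uniformly for $u$ in any norm compact set.

We can therefore choose recursively $0=P_0<P_1<\cdots$ and $g_k\in D_{P_k}$, vanishing on $Y_{P_{k-1}}$ and with $\|S^*g_k\|_1\geq\delta$, such that
\begin{equation}\label{noise}
\Psi(S^*(e_\xi^*+tg_k+d_\gamma^*))\geq\Psi(S^*(e_\xi^*+tg_k))-2^{-k}
\end{equation}
whenever $\rk\xi\leq P_{k-1}$, $|t|\leq1$ and $\rk\gamma=P_k$.

Fix $j$, and apply Lemma \ref{coefficients} with $n=n_j$ to the indices $k\geq j$. Then $\alpha_k^2\geq\beta_k/4-2^{-k}$, so $\sum\alpha_k^2\geq n_j/4-1$. For every choice of signs, the steps $(P_k,j,\alpha_k,\pm g_k)$ form a chain $\gamma$. Choose the signs one at a time according to \eqref{convex}. By \eqref{noise},
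$$\Psi(S^*e_\gamma^*)\geq\Psi(0)+c\,\frac{n_j/4-1}{m_j^2}-1.$$
The right side tends to infinity with $j$, while $S^*e_\gamma^*\in\K$. This is a contradiction.

\vskip 6pt
\noindent{\bf Step 2. The operator $S$ is compact.}
The formula $\varphi(Rg)=\int g\,S^*\varphi\,d\mu$, for $\varphi\in Y^*$, defines a weak$^*$-to-weak continuous operator $R:L_\infty(\mu)\to Y$. By Step 1, $\dist(Rg_k,X)\to0$ for every weak$^*$ null sequence $(g_k)$ in $L_\infty(\mu)$.

Suppose that $S$ is not compact. Then $\K$ contains a weakly null sequence $(u_k)$ which is bounded away from zero. We may assume that the functions $\operatorname{sign}u_k$ converge weak$^*$ to some $g$, since the unit ball of $L_\infty(\mu)$ is weakly compact in $L_2(\mu)$. The functions $g_k=(\operatorname{sign}u_k-g)/2$ are weak$^*$ null and bounded by $1$. Since $\liminf\int g_ku_k\,d\mu>0$, we have $\liminf\|Rg_k\|>0$.

For finite $F\subseteq\N$ put $g_F=\prod_{k\in F}g_k$. For fixed $F$, the sequence $(g_Fg_k)_k$ is weak$^*$ null. So, after passing to a subsequence, $\dist(Rg_F,X)<4^{-\max F}$ for all nonempty $F$. Hence there are $y_F\in Y$ with $\sum_F\|y_F\|<\infty$ and $Rg_F-y_F\in X$ for all $F$.

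A function on a cube which is affine in each variable attains its maximal modulus at a vertex. Therefore $U\chi_F=g_F$ defines a contraction $U:C(\Delta)\to L_\infty(\mu)$. The operator
$$f\mapsto RUf-\sum_F\hat f(F)y_F$$
maps the Walsh functions, and hence all of $C(\Delta)$, into $X$. By hypothesis it is compact. The subtracted operator is nuclear, so $RU$ is compact too. But the sequence $RU\chi_{\{k\}}=Rg_k$ is weakly null and not norm null, a contradiction.
\end{proof}

\section{Obstructions to embeddings}

\begin{proposition}\label{obstructions}
Suppose that $Y$ is any Banach space with the scalar-plus-compact property and $X$ is a separable closed subspace of $Y$.
\begin{enumerate}
\item $Y$ does not contain $c_0$.
\item If $Y$ contains $\ell_1$, then every operator from $C([0,1])$ into $X$ is compact.
\item If $Y$ is an $\LL$-space not containing $\ell_1$, then $X^*$ is separable.
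\end{enumerate}
\end{proposition}

\begin{proof}
Every operator on $Y$ is either compact or Fredholm.

(1) If $Y$ contains $c_0$, then it contains a copy of $c_0$ of infinite codimension. By the Josefson--Nissenzweig theorem, there is a noncompact operator from $Y$ into this copy. It is not Fredholm, a contradiction.

(2) Let $R:C([0,1])\to X$ be noncompact, and choose a bounded sequence $(g_k)$ whose image has no convergent subsequence. By (1) and (F1), $R$ is weakly compact. So $R^{**}$ is a weakly compact operator into $X$. As $C([0,1])^{**}$ is injective, the map sending the basis of a copy of $\ell_1$ in $Y$ to $(g_k)$ extends to an operator $U:Y\to C([0,1])^{**}$. Then $R^{**}U$ is a weakly compact operator on $Y$ which is not compact. It is not Fredholm either, because $Y$ is not reflexive. This is a contradiction.

(3) By the definition of an $\LL$-space, $X$ lies in the closure of an increasing sequence of subspaces of $Y$ which are uniformly isomorphic to spaces $\ell_\infty^n$. This closure is a separable $\LL$-space not containing $\ell_1$. By (F2) it has separable dual, and hence so does $X$.
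\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} F. Albiac, N. Kalton, \emph{Topics in Banach space theory}, Springer, 2006.

\bibitem{AA} D. Alspach, S. Argyros, \emph{Complexity of weakly null sequences}, Dissertationes Math. 321 (1992).

\bibitem{seven} S. Argyros, D. Freeman, R. Haydon, E. Odell, Th. Raikoftsalis, Th. Schlumprecht, D. Zisimopoulou, \emph{Embedding uniformly convex spaces into spaces with very few operators}, J. Funct. Anal. 262 (2012), 825--849.

\bibitem{AGM} S. Argyros, I. Gasparis, P. Motakis, \emph{On the structure of separable $\LL$-spaces}, Mathematika 62 (2016), 685--700.

\bibitem{AH} S. Argyros, R. Haydon, \emph{A hereditarily indecomposable $\LL$-space that solves the scalar-plus-compact problem}, Acta Math. 206 (2011), 1--54; arXiv:0903.3921.

\bibitem{AMT} S. Argyros, S. Mercourakis, A. Tsarpalias, \emph{Convex unconditionality and summability of weakly null sequences}, Israel J. Math. 107 (1998), 157--193.

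\bibitem{AM} S. Argyros, P. Motakis, \emph{The scalar-plus-compact property in spaces without reflexive subspaces}, Trans. Amer. Math. Soc. 371 (2019), 1887--1924.

\bibitem{AR} S. Argyros, Th. Raikoftsalis, \emph{The cofinal property of the reflexive indecomposable Banach spaces}, Ann. Inst. Fourier 62 (2012), 1--45.

\bibitem{B} J. Bourgain, \emph{On separable Banach spaces, universal for all separable reflexive spaces}, Proc. Amer. Math. Soc. 79 (1980), 241--246.

\bibitem{BD} J. Bourgain, F. Delbaen, \emph{A class of special $\LL$ spaces}, Acta Math. 145 (1980), 155--176.

\bibitem{D} J. Diestel, \emph{Sequences and series in Banach spaces}, Springer, 1984.

\bibitem{DU} J. Diestel, J. Uhl, \emph{Vector measures}, Amer. Math. Soc., 1977.

\bibitem{FOS} D. Freeman, E. Odell, Th. Schlumprecht, \emph{The universality of $\ell_1$ as a dual space}, Math. Ann. 351 (2011), 149--186.

\bibitem{GM} W. T. Gowers, B. Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

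\bibitem{H} J. Hagler, \emph{Some more Banach spaces which contain $\ell^1$}, Studia Math. 46 (1973), 35--42.

\bibitem{Ke} A. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{KS} P. Koszmider, Z. Silber, \emph{On subspaces of indecomposable Banach spaces}, arXiv:2408.12382.

\bibitem{LR} J. Lindenstrauss, H. Rosenthal, \emph{The $\mathcal L_p$ spaces}, Israel J. Math. 7 (1969), 325--349.

\bibitem{LS} R. Liu, J. Shen, \emph{Duals of separable Banach spaces as Calkin algebras and universal ideal quotients}, arXiv:2609.32334.

\bibitem{MR} B. Maurey, H. Rosenthal, \emph{Normalized weakly null sequence with no unconditional subsequence}, Studia Math. 61 (1977), 77--98.

\bibitem{OS} E. Odell, Th. Schlumprecht, \emph{A universal reflexive space for the class of uniformly convex Banach spaces}, Math. Ann. 335 (2006), 901--916.

\bibitem{P} A. Pe\l czy\'nski, \emph{Banach spaces on which every unconditionally converging operator is weakly compact}, Bull. Acad. Polon. Sci. 10 (1962), 641--648.

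\bibitem{PS} A. Pe\l czy\'nski, Z. Semadeni, \emph{Spaces of continuous functions III}, Studia Math. 18 (1959), 211--222.

\bibitem{R} H. Rosenthal, \emph{On quasi-complemented subspaces of Banach spaces, with an appendix on compactness of operators from $L^p(\mu)$ to $L^r(\nu)$}, J. Funct. Anal. 4 (1969), 176--214.

\bibitem{S} Th. Schlumprecht, \emph{An arbitrarily distortable Banach space}, Israel J. Math. 76 (1991), 81--95.

\bibitem{St} C. Stegall, \emph{Banach spaces whose duals contain $\ell_1(\Gamma)$ with applications to the study of dual $L_1(\mu)$ spaces}, Trans. Amer. Math. Soc. 176 (1973), 463--477.

\bibitem{Z} M. Zippin, \emph{The separable extension problem}, Israel J. Math. 26 (1977), 372--387.

\end{thebibliography}

\end{document}
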